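# Product structure in fibres, and the bound $G(k)<5k$ in Waring's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\limsup_{k\to\infty}G(k)/k<4.985$. The best previous bound was $6.1918$, and the limit superior is at least $4$. The new ingredient is a structural fact about the large values of a Weyl sum over products of primes: on the fibres of the maps $\alpha\mapsto m^k\alpha$, they are either few or dense in a Cartesian product.

## 1. Introduction

Let $G(k)$ be the least $s$ such that every sufficiently large integer is a sum of at most $s$ positive $k$th powers. Congruences modulo $4k$ show that $G(k)\ge 4k$ when $k\ge4$ is a power of $2$. It has been expected since Hardy and Littlewood that $G(k)\le 4k$ for all $k$, so that $\limsup G(k)/k$ should equal $4$.

The analytic problem behind $G(k)$ is to find the smallest moment at which a Weyl sum over smooth numbers has its conjectured size. Brüdern and Wooley [5] showed that for $k=4$ this moment is below $12$. Wang and Zhao [15] have since treated sums of eleven biquadrates.

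For general $k$, Brüdern and Wooley [6] proved $G(k)\le\lceil k(\log k+4.20032)\rceil$. In November 2026, Chow and Dietmann [7] proved $G(k)\ll k$ and announced the bound $8.4k$. Davidson [8] obtained $G(k)<6.873k$ for all $k$. Following work of Wooley [19], Davidson and Wooley [9] reached
$$\limsup_{k\to\infty}G(k)/k\le 6.1918 .$$
We remove more than half of the remaining gap to $4$.

**Theorem 1.1.** *One has $\limsup_{k\to\infty}G(k)/k<4.985$. In particular, $G(k)<5k$ for all sufficiently large $k$.*

**Theorem 1.2.** *Let $k$ be sufficiently large.*

*(a) If $k$ is not a power of $2$, then for some $c=c(k)>0$ all but $O(N^{1-c})$ positive integers up to $N$ are sums of at most $5k/2$ positive $k$th powers.*

*(b) The number of integers up to $N$ that are sums of $k$ positive $k$th powers is $\gg N^{0.775}$.*

In (a), Davidson [8] needs about $3.4365k$ summands, and a sharp moment of order $6.1918k$ corresponds to about $3.1k$. In (b), Wooley's admissible exponents [17] give the exponent $0.7215\ldots-o(1)$.

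We do not reach the conjectured constant $4$. Our threshold for $k$ is effective but very large, so we obtain nothing new for small exponents.

### The method

Chow and Dietmann sum over products of primes from disjoint intervals, and remove a factor $m=p_1\cdots p_D$ at each stage. They bound the number of large values on each fibre of $\alpha\mapsto m^k\alpha$ by the Halász–Montgomery argument. If the normalised Gram entries are $O(X^{-\beta})$, this controls normalised values down to $X^{-\beta/2}$.

A fibre is a copy of $\prod_i\mathbb Z/p_i^k\mathbb Z$. The primes can be removed in any order, so projections of the set of large values again consist of large values. We show in §4 that unless this set is small, one of its projections has a fibre that is dense in a Cartesian product.

The Fourier transform of a product measure factorises. This allows us, in §3, to replace the Gram entries by their squares, and so to control values down to $X^{-\beta}$. It also strengthens the efficient differencing of Vaughan [13] and Wooley [16].

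The product structure was suggested by the product lemma of Einsiedler and Katok [10] in measure rigidity, and its proof is related to correlation rounding [12]. We take the choice of variables and the Gram argument from [7], and the form of the moment recursion from [8].

Apart from classical facts about the circle method [14], we use only Vinogradov's mean value theorem [4, 18] and its consequence for Weyl sums [3, Theorem 5]. These state that
$$\int_{[0,1]^d}\Big|\sum_{1\le y\le H}e(\theta_1y+\dots+\theta_dy^d)\Big|^{d(d+1)}d\boldsymbol\theta\ll H^{d(d+1)/2+\varepsilon},\tag{1.1}$$
and that, when $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$,
$$\sum_{1\le x\le P}e(\alpha x^k)\ll P^{1+\varepsilon}\big(q^{-1}+P^{-1}+qP^{-k}\big)^{1/(k(k-1))}.\tag{1.2}$$

We write $e(z)=e^{2\pi iz}$, and $|E|$ for cardinality or measure. Unlabelled integrals are over $\mathbb R/\mathbb Z$. Implied constants may depend on $k$, $\varepsilon$ and other fixed parameters, but not on the large quantities $P$ and $X$.

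## 2. Exponential sums to powerful moduli

Let $R\le X$ be squarefree, with $O(1)$ prime factors, all exceeding $k$. Since $R^k$ has $O(1)$ divisors,
$$\sum_{0<|h|\le B}(h,Q)\ll B\qquad(Q\mid R^k,\ B\ge0).\tag{2.1}$$

Fix $x_*$ coprime to $R$. We write $\sum^*$ for a sum over those $x\equiv x_*\pmod R$ that lie in a given interval containing at most $X$ integers. All estimates are uniform in $x_*$ and in the interval.

For $1\le\nu\le k$, say that $F\in\mathbb Z[x]$ has *type $\nu$* if, modulo each prime $p\mid R$, it is a nonzero multiple of $x^\nu$. Two facts follow.

* **(F1)** If $x\equiv y\equiv x_*\pmod R$ and $Q\mid R^k$, then $F(x)\equiv F(y)\pmod Q$ if and only if $x\equiv y\pmod Q$. Indeed, for $x\neq y$ the quotient $(F(x)-F(y))/(x-y)$ is congruent modulo $R$ to the unit $F'(x_*)$.
* **(F2)** For $j<\nu$, the polynomial $F^{(j)}/j!$ has type $\nu-j$. If $\nu\ge2$ and $h$ is a nonzero multiple of $R$, then $F_h(x)=(F(x+h)-F(x))/h$ has type $\nu-1$.

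Put
$$U_F(w)=X^{-1}\sum\nolimits^* e(wF(x)),\qquad \beta_d(r)=\frac{\min\{1,\,d+1-r\}}{d(d+1)}.$$
Part (ii) of the next lemma is a congruence version of Heath-Brown's derivative test [11]. Related estimates appear in [8, 9].

**Lemma 2.1.** *Let $Q\mid R^k$ and $a\in\mathbb Z$, and let $F$ have type $\nu\ge 2$.*

*(i) One has $U_F(a/Q)\ll RX^\varepsilon\big((a,Q)^{1/2}Q^{-1/2}+Q^{1/2}X^{-1}\big)$.*

*(ii) If $(a,Q)=1$, $2\le d<\nu$ and $Q=X^r$ with $1\le r\le d+1$, then $U_F(a/Q)\ll R^2X^{\varepsilon-\beta_d(r)}$.*

*Proof.* (i) We may assume that $(a,Q)=1$. Complete the sum modulo $Q^*=\operatorname{lcm}(Q,R)$. Each complete sum factors over the prime powers $p^n\,\|\,Q^*$.

If $n=1$, the local sum has one term. If $n\ge2$, its phase is $(a'F(x)+bx)/p^n$ with $p\nmid a'$. Shifting by multiples of $p^{\lceil n/2\rceil}$ leaves only those $x$ with $a'F'(x)+b\equiv0\pmod{p^{\lfloor n/2\rfloor}}$. By (F1) applied to $F'$, there are at most $p^{\lceil n/2\rceil}$ of these. Hence the complete sums are at most $(QR)^{1/2}$ in modulus, and
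$$XU_F(a/Q)\ll (QR)^{1/2}(X/Q^*+\log 2Q^*).$$

(ii) If $r\le3/2$, use (i). If $3/2<r<(d+1)/2$, then $d\ge3$ and $r\le d-1$, so $\beta_{d-1}(r)\ge\beta_d(r)$. After decreasing $d$, we may therefore assume that $r\ge(d+1)/2$.

Let
$$m=\prod_{p\mid R}p^{\max\{1,\lceil v_p(Q)/(d+1)\rceil\}},\qquad m_0=Q/(Q,m^d).$$
Then
$$R\mid m,\quad Q\mid m^{d+1},\quad m_0\mid m,\quad m\le R^{d+1}m_0,\quad X^{1/2}\le m\le RQ^{1/(d+1)}.$$
If $m>X$, then $X^{\beta_d(r)}\le R$ and there is nothing to prove. Otherwise put $H=\lfloor X/m\rfloor$, so that $H\le m$. Modulo $1$,
$$\frac{aF(x+my)}Q\equiv\frac{aF(x)}Q+\sum_{j=1}^d\theta_j(x)y^j,\qquad \theta_j(x)=\frac{am^jF^{(j)}(x)}{j!\,Q}.$$

Put $t=d(d+1)/2$ and
$$W(\boldsymbol\theta)=\max_{H'\le H}\Big|\sum_{1\le y\le H'}e(\theta_1y+\dots+\theta_dy^d)\Big|.$$
Detecting the condition $y\le H'$ with a Dirichlet kernel, we see from (1.1) that $\int_{[0,1]^d} W^{2t}\ll H^{t+\varepsilon}$. Averaging over the shifts $my$ gives
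$$HX|U_F(a/Q)|\ll\sum_xW(\boldsymbol\theta(x)),$$
where $x\equiv x_*\pmod R$ runs over an interval of length at most $2X$.

Let $\Omega(\boldsymbol\theta)$ count those $x$ with $\|\theta_j-\theta_j(x)\|\le\frac12H^{-j}$ for all $j$. Let $\mathcal N$ count the pairs $x,x'$ with $\|\theta_j(x)-\theta_j(x')\|\le H^{-j}$ for all $j$. Integrating over $[0,1]^d$, we have $\int\Omega\ll XH^{-t}$ and $\int\Omega^2\le\mathcal NH^{-t}$. By partial summation and Hölder's inequality,
$$\sum_xW(\boldsymbol\theta(x))\ll H^t\int\Omega W\le H^t\Big(\int\Omega\Big)^{1-1/t}\Big(\int\Omega^2\Big)^{1/2t}\Big(\int W^{2t}\Big)^{1/2t}.$$
Thus
$$U_F(a/Q)\ll X^\varepsilon(\mathcal N/X^2)^{1/2t}.\tag{2.2}$$

It remains to bound $\mathcal N$. By (F1) and (F2), the value $\theta_d(x)\in m_0^{-1}\mathbb Z/\mathbb Z$ determines $x$ modulo $m_0$, and is determined by it. Given $x'$, there are therefore $O(R^{d+1}+mH^{-d})$ possibilities for $x$ modulo $m$.

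Next, $\theta_{d-1}(x+mz)\equiv\theta_{d-1}(x)+dz\,\theta_d(x)\pmod1$. So if $x$ and $x+mz$ are both paired with $x'$, then
$$|z|\le4H,\qquad \|dz\,\theta_d(x')\|\le(4d+2)H^{1-d}.$$
Let $n(x')$ be the number of such $z$. A fixed $z\ne0$ is counted for $O((z,m_0)+m_0H^{1-d})$ classes $x'$ modulo $m_0$. By (2.1),
$$\sum_{x'}n(x')\ll X(1+H/m_0+H^{2-d})\ll R^{d+1}X.$$
Since $mH^{-d}\ll R^{d+1}X^{r-d}$, we obtain $\mathcal N\ll R^{2d+2}X(1+X^{r-d})$. Now (ii) follows from (2.2). ∎

Small denominators will be handled by positivity.

**Lemma 2.2.** *Let $\Phi(n)=\sum_w\gamma(w)e(wn)$ be a nonnegative function on $\mathbb Z/R^k\mathbb Z$ with mean $\mu$. For $Q\mid R^k$, let $\Phi_Q$ be the part of this sum in which $w$ has exact denominator $Q$. Then $\Phi_Q$ has period $Q$, and $|\Phi_Q|$ has mean $O(\mu)$.*

*Proof.* The function $\sum_{Q'\mid Q}\Phi_{Q'}$ is the average of $\Phi$ over residue classes modulo $Q$. It is therefore nonnegative with mean $\mu$. Apply Möbius inversion. ∎

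By (F1), it follows that for $Q\le X$, all integers $l,n$, and $F$ of any type,
$$X^{-1}\sum\nolimits^*|\Phi_Q(lF(x)+n)|\ll(l,Q)\mu.\tag{2.3}$$

## 3. Mean squares over Cartesian products

Define $\kappa(\delta)$ for $1/65<\delta\le1$ by the following table.

| Range of $\delta$ | $\kappa(\delta)$ | Integral of $1/\kappa$ over the range |
|---|---|---|
| $(\frac12,1]$ | $2\delta-\delta^2$ | $\frac12\log3<0.54931$ |
| $(\frac16,\frac12]$ | $\dfrac{3\delta}{1+2\delta}$ | $\frac13\log3+\frac29<0.58843$ |
| $(\frac1{16},\frac16]$ | $\dfrac{\delta(4+2\delta)}{1+5\delta}$ | $\frac14\log\frac83+\frac94\log\frac{104}{99}<0.35607$ |
| $(\frac1{65},\frac1{16}]$ | $\dfrac{5\delta(1+2\delta)}{1+12\delta}$ | $\frac15\log\frac{65}{16}+\log\frac{585}{536}<0.36784$ |

Put $t_d=d(d+1)/2$ and $b_d=2/((d+1)(d^2+2d+2))$, so that $b_4=1/65$. For $d\ge5$ and $b_d<\delta\le b_{d-1}$, define
$$\frac1{\kappa(\delta)}=\max\Big\{t_d,\ \frac d2+\frac1{(d+1)\delta}\Big\}.\tag{3.1}$$
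The two entries agree at $\delta=2/(d^2(d+1))$, and so
$$\int_{b_d}^{b_{d-1}}\frac{d\delta}{\kappa(\delta)}=t_db_{d-1}-t_{d+1}b_d+\frac{\log(1+2/d+2/d^2)}{d+1}.$$
The logarithm is at most $2/d$. The sum over $d\ge5$ is thus at most $\frac3{13}+\frac25<0.63077$. Altogether,
$$2\int_0^1\frac{d\delta}{\kappa(\delta)}<4.98484.\tag{3.2}$$
Note also that $0<\kappa\le1$ and that $\kappa$ is left-continuous.

**Proposition 3.1.** *There is an absolute constant $C$ with the following property. Let $0<\delta,\rho\le1$, put $g=\lceil3/(\delta\rho)\rceil$, and let $k$ be large in terms of $\delta$ and $\rho$. Let $p_1,\dots,p_g$ be distinct primes with $k<p_i\le X^{\rho/k}$. Suppose that $W_i\subseteq\mathbb Z/p_i^k\mathbb Z$ and $|W_i|\ge X^{\rho\delta}$, and that $|c_x|\le1/X$. Then*
$$\frac1{\prod_i|W_i|}\sum_{\mathbf a\in\prod_i W_i}\Bigg|\sum_{\substack{1\le x\le X\\(x,\,p_1\cdots p_g)=1}}c_x\,e\Big(x^k\sum_{i=1}^g\frac{a_i}{p_i^k}\Big)\Bigg|^2\ll X^{C\rho-\kappa(\delta)}.$$

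*Proof.* Put $R=p_1\cdots p_g$. We may assume that $k\ge g$, so that $R\le X^\rho$. Write $A\lessapprox B$ when $A\ll X^{C'\rho}B$ for an absolute constant $C'$.

**Step 1: differencing on average.** Let $Q=\prod p_i^{e_i}$ divide $R^k$. A *weight of conductor $Q$* is a function $\gamma(\sum w_i)=\prod\gamma_i(w_i)$, where each $\gamma_i\ge0$ is supported on the fractions modulo $1$ of exact denominator $p_i^{e_i}$, and
$$\sum\gamma_i\le1,\qquad\max\gamma_i\le p_i^{-\delta e_i}.$$
For $0\le\sigma\le\frac12$, call the pair $(r,\sigma)$ *$n$-good* if
$$\sum_w\gamma(w)|U_F(lw)|\lessapprox(l,Q)^{1/2}X^{-\sigma}\tag{3.3}$$
for all weights with $X^{2\sigma}\le Q\le X^r$, all $F$ of type at least $n$, and all integers $l$. By Lemma 2.1(i), the pair $(2-2\sigma,\sigma)$ is $2$-good.

*Claim. Suppose that $(r,\sigma)$ is $n$-good, where $n\ge2$, and that $1-\sigma\ge1/(2-\delta)$. Put $\sigma'=\frac12(\sigma+\delta(1-\sigma))$. Then $(r+1-\sigma,\sigma')$ is $(n+1)$-good.*

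We use the claim at most twice, so the constants in $\lessapprox$ remain absolute.

The hypothesis on $\sigma$ says that $2\sigma'\le1-\sigma$. Hence Lemma 2.1(i) covers the range $X^{2\sigma'}\le Q\le X^{1+\sigma}$. For larger $Q$, collect prime powers one at a time to write $Q=Q_1Q_2$ with
$$(Q_1,Q_2)=1,\qquad X^{1-\sigma}\le Q_1\le X^{1-\sigma+\rho}.$$
Then $X^{2\sigma-\rho}\le Q_2\le X^r$. So (3.3) holds for the conductor $Q_2$, by hypothesis if $Q_2\ge X^{2\sigma}$ and by Lemma 2.1(i) otherwise.

Factor $\gamma=\gamma'\gamma''$ accordingly. Apply Cauchy's inequality, use $\gamma'\le Q_1^{-\delta}$, and extend the sum over the first component to all fractions $a/Q_1$. Orthogonality and (F1) give
$$\Big(\sum_w\gamma(w)|U_F(lw)|\Big)^2\le\frac{Q_1^{1-\delta}}X\Big(1+\sum_h\sum_{w''}\gamma''(w'')|U_{F_h}(lhw'')|\Big).$$
Here $h$ runs over the nonzero multiples of $\operatorname{lcm}(R,Q_1/(l,Q_1))$ with $|h|\le X$, and the interval in $U_{F_h}$ depends only on $h$. By (2.1),
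$$\sum_h(lh,Q_2)\ll R\,(l,Q)X/Q_1.$$
The right side of the previous inequality is therefore $\lessapprox(l,Q)X^{-\delta(1-\sigma)-\sigma}$. This proves the claim.

**Step 2: choice of $r$.** For $1/65<\delta\le1/2$ we obtain a $4$-good pair $(r,r\delta)$ as follows, starting each time from $(2-2\sigma,\sigma)$.

* If $\frac16<\delta\le\frac12$, take $1-\sigma=1/(1+2\delta)$. Then $r=2/(1+2\delta)$.
* If $\frac1{16}<\delta\le\frac16$, take $1-\sigma=1/(1+5\delta)$ and apply the claim once. Then $r=3/(1+5\delta)$.
* If $\frac1{65}<\delta\le\frac1{16}$, put $\Lambda=1+12\delta-\delta^2$ and take $1-\sigma=(1-\delta)/\Lambda$. One application gives $1-\sigma'=(1+5\delta)/\Lambda$, and a second gives $r=(4+2\delta)/\Lambda$. Both are permitted, because $(1-\delta)(2-\delta)-\Lambda=1-15\delta+2\delta^2>0$.

For $\delta>1/2$ put $r=1$. In each of these four ranges,
$$\delta+(1-\delta)r\delta\ge\kappa(\delta).\tag{3.4}$$
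Equality holds for $\delta>1/16$. In the last range the left side is $\delta(5+10\delta-3\delta^2)/\Lambda$, and (3.4) reduces to $\delta\le1/13$.

For $b_d<\delta\le b_{d-1}$ with $d\ge5$, put $r=\kappa(\delta)/\delta$. By (3.1) we have $t_d\kappa(\delta)\le\min\{1,d+1-r\}$, that is,
$$2\beta_d(r)\ge\kappa(\delta).\tag{3.5}$$
In every case $r\delta\le1$.

**Step 3: use of the product structure.** Choose disjoint index sets $I_0,I_1,I_2$ with
$$|I_0|=\lfloor(1-r\delta)/\rho\rfloor,\qquad|I_1|=|I_2|=\lfloor r/\rho\rfloor.$$
Any coordinates $a_i$ that we do not use may be fixed and absorbed into $c_x$. At the cost of a factor $R^2$, we restrict $x$ to one reduced class modulo $R$. Let $\mathcal M$ be the resulting mean square.

Put $\phi_i(n)=|W_i|^{-1}\sum_{a\in W_i}e(an/p_i^k)$. Then
$$\prod_{i\in I_1\cup I_2}|\phi_i(n)|\le\Phi^{(1)}(n)+\Phi^{(2)}(n),\qquad\text{where}\quad\Phi^{(j)}=\prod_{i\in I_j}|\phi_i|^2.\tag{3.6}$$
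Let $\Phi$ be either $\Phi^{(j)}$, and put $Q_\Phi=\prod_{i\in I_j}p_i^k\le X^r$. The mean of $\Phi$ is $\prod_{i\in I_j}|W_i|^{-1}\lessapprox X^{-r\delta}$.

The Fourier coefficients of $|\phi_i|^2$ form a probability distribution with maximum $|W_i|^{-1}\le X^{-\rho\delta}$. Hence, for each $Q\mid Q_\Phi$, the coefficients of $\Phi_Q$ form a weight of conductor $Q$.

**Step 4: the range $\delta\le1/65$.** Expand the square and average over the coordinates in $I_1\cup I_2$. By (3.6), it suffices to bound
$$X^{-2}\sum\nolimits_x^*\sum\nolimits_y^*\Phi_Q(x^k-y^k)\qquad(Q\mid Q_\Phi).$$
For $Q\le X$ this is $\lessapprox X^{-r\delta}=X^{-\kappa(\delta)}$, by (2.3). For $Q>X$ it equals $\sum_w\gamma(w)|U_{x^k}(w)|^2$, which is $\lessapprox X^{-\kappa(\delta)}$ by Lemma 2.1(ii) and (3.5).

**Step 5: the range $\delta>1/65$.** If $F$ has type $k-1$, then
$$X^{-1}\sum\nolimits^*\Phi(lF(x))\lessapprox(l,Q_\Phi)X^{-r\delta}.\tag{3.7}$$
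Indeed, (2.3) bounds the parts $\Phi_Q$ with $Q\le X$, and the goodness of $(r,r\delta)$ bounds the others. When $r=1$ there are no others.

Put $Q_0=\prod_{i\in I_0}p_i^k\le X^{1-r\delta}$. In $\mathcal M$, extend the sum over each $a_i$ with $i\in I_0$ to all residues. Orthogonality gives
$$\mathcal M\le X^{-\rho\delta|I_0|}\,\frac{Q_0}{X^2}\sum_h\sum\nolimits_x^*\prod_{i\in I_1\cup I_2}\big|\phi_i\big((x+h)^k-x^k\big)\big|,$$
where $h$ runs over the multiples of $\operatorname{lcm}(R,Q_0)$ with $|h|\le X$. For $h\ne0$, apply (3.6) and then (3.7) with $l=h$, and sum by (2.1). We obtain
$$\mathcal M\lessapprox X^{-\delta(1-r\delta)}\big(Q_0/X+X^{-r\delta}\big).$$
By (3.4), this is $\lessapprox X^{-\kappa(\delta)}$. ∎

## 4. Sets that are sparse in every large product

Write $[D]=\{1,\dots,D\}$. For $A\subseteq G_1\times\dots\times G_D$ and $J\subseteq[D]$, let $A_J$ be the projection of $A$ to the coordinates in $J$.

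Suppose that certain pairs $(S,i)$, with $S\subset[D]$ and $i\notin S$, have been declared *frozen*. Call $S$ *free* if no pair $(S,i)$ is frozen. In an ordering $i_1,\dots,i_D$ of $[D]$, call the $n$th step *frozen* if $(\{i_1,\dots,i_{n-1}\},i_n)$ is frozen.

**Lemma 4.1.** *Let $0<\delta,\eta\le1$ and $g\ge2$. Let $D$ be large in terms of $g$ and $\eta$, and let $q$ be large in terms of these parameters. Suppose that $|G_i|\le q$ for all $i$, and that the following hold.*

*(a) Every ordering of $[D]$ has at most $b$ frozen steps.*

*(b) Let $S$ be free, let $J=[D]\setminus S$, and let $I\subseteq J$ have $g$ elements. If the coordinates in $J\setminus I$ are fixed, and those in $I$ are restricted to sets $W_i\subseteq G_i$ with $|W_i|\ge q^\delta$, then at most $q^{-1}\prod_{i\in I}|W_i|$ points of $A_J$ remain.*

*Then $|A|\le q^{\delta D+(1-\delta)b+\eta D}$.*

*Proof.* Here $o(1)$ refers to $q\to\infty$. We first pass to a uniform subset, in the manner of [1].

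A *$J$-class* of a set is a nonempty fibre of its projection to $J$. By dyadic pigeonholing there are numbers $d_J$ and a subset $A'$, of size at least $|A|/\mathcal L$ with $\mathcal L=(\log q)^{O(1)}$, such that for every $J$, each $J$-class of $A$ that meets $A'$ has size in $[d_J,2d_J)$. In particular $|A'_J|\le|A|/d_J$.

Repeatedly delete from $A'$ any $J$-class with fewer than $d_J/(2^{D+1}\mathcal L)$ surviving points. At most $|A|/(2\mathcal L)$ points are deleted in all. The remaining set $B$ has size $|A|q^{-o(1)}$, and all its $J$-classes have size $d_Jq^{o(1)}$.

Put $H(J)=\log_q|B_J|$. For $J\subseteq J'$, every fibre of $B_{J'}\to B_J$ has size $q^{H(J')-H(J)+o(1)}$. For $i\in J$, put
$$h_i(J)=H(J)-H(J\setminus\{i\})\in[0,1].$$
A fibre of $B_{J'}\to B_{J'\setminus\{i\}}$ injects into a fibre of $B_J\to B_{J\setminus\{i\}}$. Therefore
$$h_i(J)\ge h_i(J')-o(1)\qquad(i\in J\subseteq J').\tag{4.1}$$

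We start with $J=[D]$ and remove indices one by one, charging $h_i(J)$ for the removal of $i$. The total charge is $\log_q|B|$. While $|J|\ge\eta D/4$, we use the first applicable rule below.

1. If $[D]\setminus J$ is not free, remove an index $i$ for which $([D]\setminus J,i)$ is frozen.
2. If $h_i(J)\le\delta+\eta/4$ for some $i\in J$, remove that index.
3. Otherwise remove a set $I'$ of $g-1$ indices, chosen as follows.

Let $I\subseteq J$ have $g$ elements, and take any fibre of $B_J\to B_{J\setminus I}$. By (4.1), its size is at least $q^{\sum_{i\in I}h_i(J)-o(1)}$. Its projection $W_i$ to the $i$th coordinate has size $q^{h_i((J\setminus I)\cup\{i\})+o(1)}$. This is at least $q^\delta$, by (4.1) and the failure of rule 2. Hypothesis (b) therefore gives
$$\sum_{i\in I}\Big(h_i\big((J\setminus I)\cup\{i\}\big)-h_i(J)\Big)\ge1-o(1).$$
Average this over $I$. We find a set $I'\subset J$ of size $g-1$ for which the mean of $h_i(J\setminus I')-h_i(J)$ over $i\in J\setminus I'$ is at least $1/g-o(1)$. This is the set removed by rule 3.

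Consider
$$\Psi(J)=\sum_{i\in J}(1-h_i(J))\in[0,D].$$
By (4.1), no removal increases $\Psi$ by more than $o(1)$. If $\eta D\ge8g$, each use of rule 3 decreases it by at least $\eta D/(8g)-o(1)$. So rule 3 is used at most $8g/\eta+1$ times, and its total charge is at most $\eta D/4$ when $D$ is large.

Rule 1 is used at most $b$ times, by (a). Thus rules 1 and 2 together cost at most $(\delta+\eta/4)D+(1-\delta)b$. The indices left at the end cost at most $\eta D/4$. The lemma follows. ∎

## 5. Two descent inequalities

Fix $0<\rho\le1$, and put
$$\theta=\rho/k,\qquad X_j=P^{(1-\theta)^j},\qquad T_j=X_j^\theta=X_j/X_{j+1}.$$
Let $L$ be the least index with $X_L\le P^{k^{-6}}$. It does not depend on $P$. Put
$$Z=P^{2k^{-6}},\qquad M=\lceil1/\theta\rceil,\qquad Y=X_L^{1/M}.$$
For $j<L$, let $\mathcal P_j$ be the set of primes in $(T_j/2,T_j]$. When $P$ is large, these sets are disjoint and their elements exceed $Y$.

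Choose, independently and uniformly, an integer $y\in[1,Y]$, primes $\ell_1,\dots,\ell_{M-1}\in(Y/2,Y]$, and primes $p_j\in\mathcal P_j$. Define
$$\mathbf n_L=y\ell_1\cdots\ell_{M-1},\qquad\mathbf n_j=p_j\mathbf n_{j+1},\qquad f_j(\alpha)=\mathbb E\,e(\alpha\mathbf n_j^k).$$
Then $\mathbf n_j\le X_j$, and $\mathbf n_j$ has no prime factor in any $\mathcal P_i$ with $i<j$. Chebyshev's estimates and the divisor bound give
$$\Pr(\mathbf n_j=x)\ll P^\varepsilon/X_j.\tag{5.1}$$

Say that a triple $(z,\delta,s)$ *descends* if for every $j$ with $X_j>Z$ there is $j'\in(j,L]$ such that
$$\int_{|f_j|\ge X_j^{-z}}|f_j|^s\ll(X_j/X_{j'})^{-k(1-\delta)}\int|f_{j'}|^s.\tag{5.2}$$

Both proofs of descent begin with the same reduction. Fix $j<j'$, and write $X=X_j$ and $\Delta=X_j/X_{j'}$. For $\mathbf p\in\prod_{j\le i<j'}\mathcal P_i$, let $m(\mathbf p)\asymp\Delta$ be the product of its entries. Then
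$$f_j(\alpha)=\mathbb E_{\mathbf p}\,f_{j'}(m(\mathbf p)^k\alpha).$$
For $\lambda,\pi\in\{1,\frac12,\frac14,\dots\}$, put
$$B_\lambda=\{\beta:|f_{j'}(\beta)|\ge\lambda\},\qquad\mathcal G(\alpha)=\{\mathbf p:m(\mathbf p)^k\alpha\in B_\lambda\}.$$
Let $E=E(\lambda,\pi)$ be the set of $\alpha$ for which $\mathcal G(\alpha)$ has density in $[\pi,2\pi)$.

By dyadic pigeonholing, every $\alpha$ with $|f_j(\alpha)|\ge X^{-z}$ lies in one of $O(\log^2P)$ such sets, with $\lambda\ge X^{-z}/4$ and $|f_j(\alpha)|\ll\lambda\pi\log P$. Also $\lambda^s|B_\lambda|\le\int|f_{j'}|^s$. Hence (5.2) follows if, for these $\lambda$ and some fixed $c>0$,
$$\pi^s|E|\ll P^{-c}\Delta^{-k(1-\delta)}|B_\lambda|.\tag{5.3}$$

**Proposition 5.1.** *Let $0<\delta_1<\delta\le1$ and $0<2z<\kappa(\delta_1)$. If $\rho$ is small enough, and then $k$ is large enough, the triple $(z,\delta,s)$ descends for every $s\ge k(1-\delta_1)$.*

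*Proof.* Take $\rho$ with $(C+6)\rho\le\kappa(\delta_1)-2z$, where $C$ is the constant in Proposition 3.1. Put $\eta=(\delta-\delta_1)/2$ and $g=\lceil3/(\delta_1\rho)\rceil$. Choose $D\ge4/\eta$ large enough for Lemma 4.1, and suppose that $k\ge D(2^D+1)$. Then $D^2\theta\le\frac12$.

Take $j'=j+D$. This is less than $L$, since $X_{j'}\ge X^{1/2}>X_L$. Label the entries of $\mathbf p$ by $[D]$, and put $T=T_j$ and $q=T^k=X^\rho$. Let $b\ge0$ be the integer with $T^{-b-1}<\pi\le T^{-b}$.

*Choosing the primes.* Fix $\alpha\in E$ and $\mathbf p\in\mathcal G(\alpha)$. Declare $(S,i)$ frozen if, among the members of $\mathcal G(\alpha)$ that agree with $\mathbf p$ on $S$, a proportion at least $1/(2D)$ also agree with it at $i$.

Given the entries on $S$, at most $2D$ values of $p_i$ make $(S,i)$ frozen. So, for a given ordering, the tuples in $\mathcal G(\alpha)$ with at least $b+2$ frozen steps have density
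$$\ll(T^{-1+D\theta}\log P)^{b+2}=o(T^{-b-1})$$
among all tuples. Here we assumed $b+2\le D$, since otherwise there are no such tuples. It follows that some $\mathbf p\in\mathcal G(\alpha)$ has at most $b+1$ frozen steps in every ordering. Choose such a $\mathbf p$.

For each free $S$, the union bound provides a tuple $\mathbf p^S\in\mathcal G(\alpha)$ that agrees with $\mathbf p$ on $S$ and differs from it at every other index.

There are $O(T^{D(2^D+1)})=O(q)$ possibilities for $\mathbf p$, the frozen pairs and the tuples $\mathbf p^S$. Thus these data are constant on a measurable set $E'\subseteq E$ with $|E'|\gg|E|/q$.

*Bounding a fibre.* Put $m=m(\mathbf p)$. The map $\alpha\mapsto m^k\alpha$ sends $E'$ into $B_\lambda$. Parametrise one of its fibres as
$$\alpha=\alpha_0+\sum_{i=1}^D\frac{a_i}{p_i^k},\qquad\mathbf a\in\prod_{i=1}^D\mathbb Z/p_i^k\mathbb Z,$$
and let $A$ be the set of $\mathbf a$ for which $\alpha\in E'$.

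Let $S$ be free, and put $u=m(\mathbf p^S)$. Then $p_i\mid u$ exactly when $i\in S$. Hence
$$f_{j'}(u^k\alpha)=\sum_x\Pr(\mathbf n_{j'}=x)\,e(u^k\alpha_0x^k)\,e\Big(x^k\sum_{i\notin S}\frac{u^ka_i}{p_i^k}\Big).$$
This function depends only on the coordinates outside $S$, and its modulus is at least $X^{-z}/4$ on $A$. Its coefficients are supported on integers coprime to $m$, and are $O(X^{2\rho-1})$ by (5.1). For $i\notin S$, multiplication by $u^k$ permutes $\mathbb Z/p_i^k\mathbb Z$.

Apply Proposition 3.1 and Chebyshev's inequality on any product of $g$ sets of size at least $q^{\delta_1}$, with the other coordinates fixed. The proportion of this product that lies in $A_{[D]\setminus S}$ is
$$\ll X^{2z+(C+4)\rho-\kappa(\delta_1)}\le q^{-2}.$$
So Lemma 4.1 applies, with $\delta_1$ and $b+1$ in place of $\delta$ and $b$. It gives
$$|A|\le q^{(\delta_1+\eta)D+(1-\delta_1)(b+1)}.$$

Integrate this bound over $B_\lambda$. Since $\pi^s\le q^{-(1-\delta_1)b}$, we obtain
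$$\pi^s|E|\ll q^{(\delta_1+\eta)D+2}\Delta^{-k}|B_\lambda|.$$
Finally $\Delta^{k\delta}\ge q^{\delta(D-1)}\ge q^{(\delta_1+\eta)D+3}$, and (5.3) follows. ∎

When $\delta$ tends to zero with $k$, we use the Gram argument of [7]. This range will cost only an arbitrarily small multiple of $k$ variables.

**Proposition 5.2.** *Let $k$ be large and $\frac12k^{-4}\le\delta\le10^{-20}$. Put $d=\lfloor\delta^{-1/20}\rfloor$ and $z=d\delta/8$. Then $(z,\delta,s)$ descends for every $s\ge2k+2$.*

*Proof.* We have $10\le d\le k^{1/4}$ and $z\le1/(8d^2)$. Choose $j'$ with $X^{d/(2k)}\le\Delta\le X^{d/k}$, and put $X'=X_{j'}$. Again $j'<L$.

*Choosing the primes.* We use a maximality argument familiar from work on sunflowers [2]. For a set $S$ of indices in $[j,j')$, put $T_S=\prod_{i\in S}T_i$. Given $\alpha\in E$, choose $S$ and entries $\mathbf p_S$ to maximise
$$T_S^{-1/2}\Pr(\mathbf p\in\mathcal G(\alpha)\mid\mathbf p_S).$$
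Comparison with the empty set shows that this conditional probability is at least $\pi T_S^{1/2}$. In particular $T_S\le\pi^{-2}$.

By maximality, among the members of $\mathcal G(\alpha)$ that extend $\mathbf p_S$, any given value of an entry $p_i$ with $i\notin S$ has frequency at most $T_i^{1/2}/|\mathcal P_i|=o(1)$.

Now draw two random tuples $\mathbf p,\mathbf p'$ that share their entries on $S$ and are otherwise independent. With probability at least
$$\tfrac12T_S^{-1}(\pi T_S^{1/2})^2=\tfrac12\pi^2,$$
both lie in $\mathcal G(\alpha)$ and they differ at every index outside $S$. By Fubini's theorem, some fixed $S,\mathbf p,\mathbf p'$ have these properties for all $\alpha$ in a set $E'\subseteq E$ with $|E'|\gg\pi^2|E|$.

*Bounding a fibre.* Put $R=\prod_{i\notin S}p_i\le X^{d/k}$. A fibre of $\alpha\mapsto m(\mathbf p)^k\alpha$ is a union of at most $\pi^{-2k}$ cosets of $R^{-k}\mathbb Z/\mathbb Z$.

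Suppose that one coset contains $n$ points of $E'$. As $m(\mathbf p')$ is coprime to $R$, multiplication by $m(\mathbf p')^k$ takes them to distinct points $\beta_0+w\in B_\lambda$, with $w\in R^{-k}\mathbb Z/\mathbb Z$.

Choose unimodular numbers $\xi_w$ with $\xi_wf_{j'}(\beta_0+w)\ge\lambda$, and put $\Phi(t)=|\sum_w\xi_we(wt)|^2$. Cauchy's inequality and (5.1) give
$$n^2\lambda^2\ll\frac{P^\varepsilon}{X'}\sum_{\substack{1\le x\le X'\\(x,R)=1}}\Phi(x^k).$$
The function $\Phi$ has mean $n$, and the moduli of its Fourier coefficients sum to at most $n^2$.

For $Q\le X'$, the values $x^k$ in this sum meet each class modulo $Q$ only $O(X'/Q)$ times. By Lemma 2.2, the parts $\Phi_Q$ with $Q\le X'$ contribute $O(P^\varepsilon n)$.

Since $R^k\le X^d\le (X')^{d+1}$, the other parts are covered by Lemma 2.1(ii), with $X'$ and $d+1$ in place of $X$ and $d$. After summing over the reduced classes modulo $R$, they contribute
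$$\ll P^\varepsilon n^2R^3(X')^{-1/((d+1)(d+2))}\ll n^2X^{-1/(2d^2)}=o(n^2\lambda^2).$$
Therefore $n\ll P^\varepsilon X^{2z}$, and so
$$\pi^{2k+2}|E|\ll P^\varepsilon X^{d\delta/4}\Delta^{-k}|B_\lambda|.$$
As $\Delta^{k\delta}\ge X^{d\delta/2}$, this proves (5.3). ∎

## 6. The moment estimate

Call $(s,\delta)$ *admissible* if
$$\int|f_j|^s\ll Z^kX_j^{-k(1-\delta)}\qquad(0\le j\le L).$$
The pair $(0,1)$ is admissible, and admissibility is preserved when $s$ or $\delta$ increases.

**Lemma 6.1.** *Let $(s,\delta)$ be admissible, let $0<\delta'<\delta$ and $z>0$, and put $s'=s+k(\delta-\delta')/z$. If $(z,\delta',s')$ descends, then $(s',\delta')$ is admissible.*

*Proof.* Use downward induction on $j$. The bound is trivial when $X_j\le Z$. Otherwise, the set where $|f_j|<X_j^{-z}$ contributes at most
$$X_j^{-z(s'-s)}\int|f_j|^s\ll Z^kX_j^{-k(1-\delta')}.$$
The remaining contribution is bounded by (5.2) and the inductive hypothesis. ∎

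**Theorem 6.2.** *Let $0\le\delta<1$ and $v>2\int_\delta^1dt/\kappa(t)$. If $\rho$ is small enough, and then $k$ is large enough, the pair $(vk,\max\{\delta,k^{-4}\})$ is admissible.*

*Proof.* Suppose first that $\delta>0$. By Riemann integration there are numbers $1=\delta_0>\dots>\delta_n=\delta$ and $0<z_i<\kappa(\delta_i)/2$ with
$$\sum_{i=1}^n\frac{\delta_{i-1}-\delta_i}{z_i}<v.$$
Let $s_i$ be $k$ times the $i$th partial sum. Since $z_i<\frac12$, we have $s_i\ge2k(1-\delta_i)$.

By left-continuity, we can choose $0<\delta_i'<\delta_i$ with $2z_i<\kappa(\delta_i')$ and $1-\delta_i'\le2(1-\delta_i)$. Proposition 5.1 shows that each of the finitely many triples $(z_i,\delta_i,s_i)$ descends. Now apply Lemma 6.1 repeatedly.

Suppose next that $\delta=0$. Fix $v'$ with $2\int_0^1dt/\kappa(t)<v'<v$, and note that $v'>2$. Let $0<\delta_*\le10^{-20}$ be a small constant. By the first part, $(v'k,\delta_*)$ is admissible.

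Use Proposition 5.2 and Lemma 6.1 to halve the second entry until it is at most $k^{-4}$. The total increase in the first entry is at most
$$8k\sum_{i\ge1}\big\lfloor(2^i/\delta_*)^{1/20}\big\rfloor^{-1}.$$
This is less than $(v-v')k$ if $\delta_*$ was chosen small enough. ∎

*Proof of Theorem 1.2(b).* We have
$$\int_{0.225}^1\frac{dt}{\kappa(t)}=\tfrac12\log3+\tfrac13\log\tfrac{20}9+\tfrac{11}{60}<0.9989.$$
So Theorem 6.2 applies with $v=2$ and some $\delta<0.225$. For large $k$ it gives $\int|f_0|^{2k}\ll P^{-0.775k}$.

By orthogonality and Cauchy's inequality, the sum of $k$ independent copies of $\mathbf n_0^k$ takes $\gg P^{0.775k}$ values. All of them are at most $kP^k$. ∎

## 7. Proof of Theorems 1.1 and 1.2(a)

Take $v=4.9849$, and let $u$ be the least even integer with $u\ge vk+2$. Write $f=f_0$. By (3.2) and Theorem 6.2, for a suitable $\rho$ and all large $k$,
$$\int|f|^{u-2}\ll P^{-k+2k^{-3}}.\tag{7.1}$$
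Given a large $N$, define $P$ by $P^k=N/(4u)$, and put
$$\psi(\alpha)=N^{-1/k}\sum_{1\le x\le N^{1/k}}e(\alpha x^k),\qquad S(q,a)=\sum_{x=1}^qe(ax^k/q).$$

**Removing the excess in (7.1).** Let $\mathfrak M$ be the union of the arcs $|q\alpha-a|\le P^{1/2}/N$ with $(a,q)=1$ and $q\le P^{1/2}$. Off $\mathfrak M$, Dirichlet's theorem and (1.2) give $\psi\ll P^{-1/(2k^2)}$.

On $\mathfrak M$, the classical approximations [14, Chapters 2 and 4] give
$$\psi(\alpha)\ll(q+N|q\alpha-a|)^{-1/k}.$$
Since $u>2k$, it follows that $\int_{\mathfrak M}|\psi|^u\ll P^{-k}$.

Put $I=\int|f|^u$. By orthogonality and (5.1), we may replace two copies of $f$ by $\psi$ at a cost of $P^\varepsilon$. Then (7.1) and Hölder's inequality give
$$I\ll P^\varepsilon\int|\psi|^2|f|^{u-2}\ll P^\varepsilon\big(P^{-k}+P^{-2k/u}I^{1-2/u}\big).$$
Hence $I\ll N^{-1+\varepsilon}$.

Put $V=Y^{1/10}$, a fixed positive power of $P$. Let $\mathfrak N$ be the union of the arcs $|\alpha-a/q|\le V/N$ with $(a,q)=1$ and $q\le V$, and let $\mathfrak n$ be its complement. The two bounds above show that $\psi\ll V^{-1/k}$ on $\mathfrak n$. So, for some $c>0$,
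$$\int_{\mathfrak n}|\psi|\,|f|^u\ll N^{-1-c}.\tag{7.2}$$

**The major arcs.** Let $t\in\{u/2,u\}$, so that $t>2k$, and let $N/2<n\le N$. If
$$\mathcal R_t(n)=\int\psi(\alpha)f(\alpha)^te(-n\alpha)\,d\alpha$$
is positive, then $n$ is a sum of $t+1$ positive $k$th powers.

Write $\mathbf n_0=\mathbf by$. Then $P\ll\mathbf bY\le P$, and every prime factor of $\mathbf b$ exceeds $V$. Thus $S(q,a\mathbf b^k)=S(q,a)$ for $q\le V$. Let $\xi$ be uniform on $[0,1]$ and independent of $\mathbf b$, and put
$$\omega(\beta)=\mathbb E\,e\big(\beta(\mathbf bY\xi)^k\big),\qquad\omega_0(\beta)=\mathbb E\,e(\beta N\xi^k).$$
Both functions are $O((1+N|\beta|)^{-1/k})$. On $\mathfrak N$, partial summation gives
$$f(a/q+\beta)=q^{-1}S(q,a)\,\omega(\beta)+O(V^2/Y),$$
and the same formula holds for $\psi$ with $\omega_0$ in place of $\omega$.

We have $|\mathfrak N|\ll V^3/N$ and $S(q,a)\ll q^{1-1/k}$. Completing the absolutely convergent singular series and integral therefore gives, uniformly in $n$,
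$$\int_{\mathfrak N}\psi f^te(-n\alpha)\,d\alpha=\mathfrak S_{t+1}(n)\,\mathfrak J(n)+o(N^{-1}).$$
Here $\mathfrak S_{t+1}(n)$ is the usual singular series for $t+1$ summands.

The factor $\mathfrak J$ is the continuous probability density of $N\xi^k+\Xi$, where $\Xi$ is independent of $\xi$ and is a sum of $t$ independent copies of $(\mathbf bY\xi)^k$. We have $0\le\Xi\le N/4$, and the density of $N\xi^k$ is at least $1/(kN)$ on $(0,N)$. Hence $\mathfrak J(n)\ge1/(kN)$.

By [14, Chapter 4], one has $\mathfrak S_s(n)\gg1$ when $s\ge4k$. The same holds when $s>2k$ and $k$ is not a power of $2$.

**Conclusion.** Take $t=u$. Then $t>4k$, so the major arcs contribute $\gg N^{-1}$. By (7.2), $\mathcal R_u(n)>0$ for all large $n$. Therefore, for all large $k$,
$$G(k)\le u+1\le4.9849\,k+5.$$
This proves Theorem 1.1.

Finally, take $t=u/2$ and suppose that $k$ is not a power of $2$. By Bessel's inequality and (7.2),
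$$\sum_n\Big|\int_{\mathfrak n}\psi f^te(-n\alpha)\,d\alpha\Big|^2\le\int_{\mathfrak n}|\psi|^2|f|^u\ll N^{-1-c}.$$
So $\mathcal R_t(n)>0$ for all but $O(N^{1-c})$ integers $n\in(N/2,N]$. Since $u/2+1\le5k/2$ for large $k$, summing over dyadic ranges proves Theorem 1.2(a). ∎
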